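\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nS}{\nabla_\Sigma}
\newcommand{\pot}{\mathcal V}

\title{Global classical solution to the hard-sphere Landau equation in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Landau equation with the hard-sphere kernel ($\gamma=1$) is considered in one periodic space variable and three velocity variables. We prove that it has a unique global classical solution for initial data of arbitrary size which are H\"older continuous, decay exponentially in velocity and contain no vacuum. The main tool is a Glimm type functional built on a high power of the solution.
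\end{abstract}

\section{Introduction}

Our subject is the spatially inhomogeneous Landau equation with planar symmetry,
\begin{equation}\label{landau}
f_t+v_1f_x=Q,\qquad
Q=\nabla_v\cdot\int_{\R^3}a(v-w)\big(f(w)\nabla_vf(v)-f(v)\nabla_wf(w)\big)\,dw,
\end{equation}
with the initial condition
\begin{equation}\label{data}
f|_{t=0}=f_0(x,v)\ge0 .
\end{equation}
Here $x\in\T=\R/\mathbb Z$, $v\in\R^3$, and $a(z)=|z|^\gamma(|z|^2\,\mathrm{Id}-z\otimes z)$ with the hard-sphere exponent $\gamma=1$. We write $\br v=(1+|v|^2)^{1/2}$ and make two assumptions.
\begin{description}
\item[(A1)] For some $\rho>0$, $e^{\rho\br v}f_0$ is bounded and uniformly H\"older continuous.
\item[(A2)] $\int f_0(x,v)\,dv>0$ for every $x$.
\end{description}
No smallness is required. For example, $f_0$ may be a local Maxwellian with any smooth velocity and any smooth positive density and temperature, or a finite sum of such functions.

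Global smooth solutions of the Landau equation are known for spatially homogeneous data \cite{DV,GS} and in perturbative regimes, such as near a Maxwellian \cite{Guo} or near vacuum \cite{Luk}. For large inhomogeneous data there are renormalized solutions with a defect measure \cite{Villani} and local classical solutions; for hard potentials see \cite{Cha,ST}. There are also regularity theorems which assume pointwise bounds on the hydrodynamic fields or on a weighted density \cite{GIMV,HS,Sn,GHS}. Whether these bounds persist is the global regularity problem. They can fail in three space dimensions when $\sqrt3<\gamma\le2$ \cite{BCG}. Large global smooth solutions have been obtained for modified models, in which either the Pauli principle bounds $f$ or the collisions are delocalized in space; see \cite{GH} and its references.

In one space dimension more is known for the Boltzmann equation with angular cutoff. Bony's interaction functional \cite{Bony} was carried over to continuous velocities by Cercignani \cite{Cer}, and it gave large strong solutions for truncated kernels \cite{BCP,Wyn}. The closest result to ours is the recent theorem of Zhu \cite{Zhu} on global well-posedness for the hard-sphere Boltzmann equation. Zhu compares the gain and loss terms pointwise and integrates along straight characteristics. The operator in (\ref{landau}) is a nonlinear diffusion, for which neither step is available. As far as we know, global regularity for general large planar data has been open for the Landau equation with any value of $\gamma$.

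We start from the method used by Zhang \cite{Zhang} for nonlinear Dirac equations. There a quantity which is not conserved is corrected by a multiple of the Bony functional, in the manner of Glimm \cite{Glimm}. Transport makes the correction pay for the production term, and smallness of the charge absorbs the errors. We apply this to $\int(\br v^8f)^p$, with a Bony functional that couples $(\br v^8f)^p$ to $f$. Smallness is recovered on short intervals, where we show that mass and entropy cannot concentrate. Two inequalities on spheres let the degenerate diffusion control the errors, and also the collisions with $v_1$ close to $w_1$, which the functional does not detect. The Bony functional of $(\br v^8f)^p$ with itself then gives the gain of integrability for a Moser iteration. Three ingredients have counterparts for the cutoff equation in \cite{Zhu}: the localized spatial kernel, an interaction weight of degree zero, and the use of entropy dissipation to pass from $|v_1-w_1|$ to $|v-w|$.

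\begin{definition}\label{def}
A classical solution on $[0,T)$ is a continuous function $f\ge0$ which is $C^\infty$ and solves the equation for $0<t<T$, and which has the following decay: for each $T'<T$ there is $\rho'>0$ such that $e^{\rho'\br v}f$ is bounded for $0\le t\le T'$.
\end{definition}

We prove the following.

\begin{theorem}\label{main}
Let $f_0$ satisfy (A1) and (A2). Then (\ref{landau})--(\ref{data}) has a unique classical solution on $[0,\infty)$. It is positive for $t>0$, it conserves mass, momentum and energy, and for every $T<\infty$,
\[
\sup_{[0,T]\times\T\times\R^3}e^{\rho\br v}f<\infty .
\]
\end{theorem}

\begin{remark}
The symmetry $f\mapsto f(\lambda^{3+\gamma}t,\lambda^{2+\gamma}x,v/\lambda)$ multiplies the mass by $\lambda^{1-\gamma}$. Thus $\gamma=1$ is critical for concentration at small relative velocities, and $\gamma<1$ is supercritical, as for the cutoff equation \cite{Zhu}. We make no claim for $\gamma<1$, nor about bounds uniform in $T$.
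\end{remark}

Section 2 uses Bony functionals to bound the moments and the collision rate and to exclude concentration. In Section 3 we construct the Glimm functional and derive a weighted $L^\infty$ bound, Proposition \ref{apriori}. In Section 4 this bound is combined with the local theory.

\section{Interaction estimates}

In Sections 2 and 3, $f$ is a classical solution on $[0,T)$, $T<\infty$, which is smooth and positive up to $t=0$. Constants $c,C>0$ may depend on $f$ and $T$, but not on times in $[0,T)$. An integral with no variables indicated is taken over all variables except $t$, and $\nabla$, $D^2$ act on the velocity. We write
\[
z=v-w,\qquad f_*=f(t,x,w),\qquad R^2=\br v^2+\br w^2,\qquad \theta=|z|^{-2}+\br v^{-2}.
\]
A bar denotes integration against $f_*\,dw$. With $b=\operatorname{div}a=-2|z|z$ and $\bar c=-\operatorname{div}\bar b=8\int|z|f_*\,dw$,
\[
Q=\nabla\cdot(\bar a\nabla f-\bar bf)=\bar a:D^2f+\bar cf .
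\]
For a smooth function $\Phi$ on $(0,\infty)$ this gives
\begin{equation}\label{renorm}
\begin{split}
&(\partial_t+v_1\partial_x)\Phi(f)+\Phi''(f)\,\bar a\nabla f\cdot\nabla f\\
&\qquad=D^2:(\bar a\Phi(f))-2\nabla\cdot(\bar b\Phi(f))+\bar c\,\big(f\Phi'(f)-\Phi(f)\big).
\end{split}
\end{equation}
Take $\Phi(s)=s\log s$ or $s^p$, $p>1$, and test with truncations of $\br v^j$. Since $f$ decays exponentially, the dissipation term is integrable against every polynomial weight, on compact subintervals of $[0,T)$. This justifies the integrations by parts below. The functionals we differentiate are locally absolutely continuous, and differential relations hold for almost every $t$.

Define
\[
M_k=\int\br v^kf,\qquad P_k=\int|z|^3R^{k-2}ff_*,\qquad N=\int|z|ff_* ,
\]
and the entropy dissipation
\begin{equation}\label{D}
D=2\int a(z)(\nabla_v-\nabla_w)\sqrt{ff_*}\cdot(\nabla_v-\nabla_w)\sqrt{ff_*}
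=4\int\bar a\nabla\sqrt f\cdot\nabla\sqrt f-8N .
\end{equation}
The weak form of the collision operator is $\int Q\varphi=\int ff_*L[\varphi]$, where
\[
L[\varphi]=\tfrac12a(z):\big(D^2\varphi(v)+D^2\varphi(w)\big)+b(z)\cdot\big(\nabla\varphi(v)-\nabla\varphi(w)\big).
\]
Mass, momentum and energy are conserved, and $\frac d{dt}\int f\log f=-D$. As usual it follows that
\begin{equation}\label{basic}
\sup_{t<T}\int f\big(\br v^2+\log_+f\big)+\int_0^TD\,dt\le C .
\end{equation}
For $\varphi=\varphi(x,v)$ and $k\ge2$ we have
\begin{align}
\Big|\int Q\varphi\Big|&\le CP_k\,\sup\big(\br v^{2-k}|D^2\varphi|\big),\label{weak1}\\
\Big|\int Q\varphi\Big|&\le CD^{1/2}\Big(\int|z|^3|\nabla\varphi|^2ff_*\Big)^{1/2}.\label{weak2}
\end{align}
The first bound follows from the formula for $L$. The second follows from (\ref{landau}) by one integration by parts and the Cauchy--Schwarz inequality.

We now introduce the Bony functional. For $0<r\le1/2$ let $\chi_r$ be the periodic function equal to $\frac12\operatorname{sgn}(s)(1-|s|/r)_+$ for $|s|\le1/2$. Suppose that $(\partial_t+v_1\partial_x)h=S$ and $(\partial_t+v_1\partial_x)\tilde h=\tilde S$. Given a weight $\psi(v,w)$, put
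\[
J=\int\chi_r(x-y)\psi(v,w)h(x,v)\tilde h(y,w),
\]
\[
\varphi(x,v)=\int\chi_r(x-y)\psi\,\tilde h(y,w)\,dy\,dw,\qquad
\tilde\varphi(y,w)=\int\chi_r(x-y)\psi\,h(x,v)\,dx\,dv .
\]
Since $\chi_r'=\delta_0-(2r)^{-1}\mathbf 1_{|s|<r}$, differentiation of $J$ gives
\begin{equation}\label{bony}
\int z_1\psi\,h(x,v)\tilde h(x,w)
=\frac{dJ}{dt}+\frac1{2r}\int_{|x-y|<r}z_1\psi\,h(x,v)\tilde h(y,w)-\int S\varphi-\int\tilde S\tilde\varphi .
\end{equation}
We call the second term on the right the nonlocal term.

The left side of (\ref{bony}) degenerates at $z_1=0$. The next lemma makes up for this. Below, $\Sigma$ is a sphere $\{|z|=\mathrm{const}\}$, with $w$ fixed unless stated otherwise, and $\nS$ is its tangential gradient. Note that $a(z)\nabla g\cdot\nabla g=|z|^3|\nS g|^2$.

\begin{lemma}\label{uncertainty}
Let $\vartheta=|z|^{-2}$ or $\vartheta=\theta$. There is an absolute constant $C$ such that for $0<\delta\le1$ and $g\in C^1(\Sigma)$,
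\[
\int_\Sigma\vartheta g^2\le\delta\int_\Sigma|\nS g|^2+\frac C\delta\int_\Sigma z_1^2\vartheta^2g^2 .
\]
\end{lemma}

\begin{proof}
Multiply $\Delta_\Sigma(z_1^2/2)=1-3z_1^2/|z|^2$ by $\vartheta g^2$ and integrate by parts. As $|z|^{-2}\le\vartheta$ and $|\nS\vartheta|\le2\vartheta^{3/2}$,
\[
\int_\Sigma\vartheta g^2\le\int_\Sigma\Big(3z_1^2\vartheta^2g^2+2|z_1|\vartheta^{3/2}g^2+2|z_1|\vartheta|g||\nS g|\Big).
\]
Young's inequality finishes the proof.
\end{proof}

Its first application concerns large velocities.

\begin{lemma}\label{moments}
For every $k\ge2$, $\ \sup_{t<T}M_k+\int_0^TP_k\,dt<\infty$.
\end{lemma}

\begin{proof}
We may take $k\ge4$; constants in this proof depend on $k$. Let $\eta=(\br v\br w/R^2)^{k/2}$. The quotient $L[\br\cdot^k]/(|z|^3R^{k-2})$ is bounded. It tends to $k-2k=-k$ as $\br w/\br v$ tends to $0$ or $\infty$, that is, as $\eta\to0$. This yields a Povzner type inequality (compare \cite{DV}),
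\begin{equation}\label{povzner}
M_k'+cP_k\le C\int\eta^2|z|^3R^{k-2}ff_* .
\end{equation}

Put $G=\sqrt{ff_*}$, and consider the spheres $|z|=\mathrm{const}$ with $v+w$ fixed. On them $R$ is constant and $|\nS\eta|\le C/R$. By (\ref{D}), $D=8\int|z|^3|\nS G|^2$. Let $K\ge1$ and $0<\delta_0\le1$. On each sphere apply Lemma \ref{uncertainty} to $\eta G$, with
\[
\vartheta=|z|^{-2},\qquad \delta^{-1}=\delta_0^{-1}+|z|^2R^{k-2}/K .
\]
Multiply by $|z|^5R^{k-2}$ and integrate over all spheres. Since $|z|\le2R$, we get
\[
\int\eta^2|z|^3R^{k-2}ff_*\le KD+C\delta_0P_k
+C\int z_1^2\eta^2\Big(\frac{R^{k-1}}{\delta_0}+\frac{R^{2k-1}}K\Big)ff_* .
\]
Set
\[
I_0=\int z_1^2ff_*,\qquad I_1=\int z_1^2\eta^2R^{2k-1}ff_*,\qquad U=I_1/K+K^{1-1/k}I_0 .
\]
We have $R^{k-1}\le R^{2k-1}/K+K^{1-1/k}$, so $\int z_1^2\eta^2R^{k-1}ff_*\le U$. Fixing $\delta_0$ small, we deduce from (\ref{povzner}) that
\begin{equation}\label{m1}
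M_k'+cP_k\le C(KD+U).
\end{equation}
At every $(v,w)$ either $|z|\ge R/4$ or $\eta\ge c$. Hence also
\begin{equation}\label{m2}
\int z_1^2R^{k-1}ff_*\le C(P_k+U).
\end{equation}

For $t_0<t_1<T$ let
\[
M=1+\sup_{[t_0,t_1]}M_k,\qquad W=M+\int_{t_0}^{t_1}(P_k+U)\,dt<\infty .
\]
We integrate (\ref{bony}) over $[t_0,t_1]$, with $h=\tilde h=f$, $r=1/2$ and three different weights. The constants do not depend on $K,t_0,t_1$.

For $\psi=z_1$ both source terms vanish, so $\int_{t_0}^{t_1}I_0\,dt\le C$.

For $\psi=z_1\br v^{k-1}$ we have $|J|\le CM$ and $|D^2\varphi|\le C\br v^{k-2}$, and $\tilde\varphi$ is affine in $w$. We use (\ref{bony}) to estimate the nonlocal term. By (\ref{weak1}) and (\ref{m2}),
\[
\int_{t_0}^{t_1}\!\int z_1^2\br v^{k-1}f(x,v)f(y,w)\,dt\le CW .
\]
Since $v_1^2\le2z_1^2+2w_1^2$ and the total mass is a positive constant,
\begin{equation}\label{m3}
\int_{t_0}^{t_1}\!\int v_1^2\br v^{k-1}f\,dt\le CW .
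\end{equation}

For $\psi=z_1\br v^k\br w^k/R$ the left side of (\ref{bony}) is $I_1$. Here $|J|\le CM^2$ and $|D^2\varphi|\le CM\br v^{k-2}$, and likewise for $\tilde\varphi$. The nonlocal term is controlled by (\ref{m3}), because $z_1^2/R\le2v_1^2/\br v+2w_1^2/\br w$. Hence $\int_{t_0}^{t_1}I_1\,dt\le CMW$.

Now take $K=\lambda M$ with $\lambda\ge1$. Then $\int_{t_0}^{t_1}U\,dt\le CW/\lambda+C(\lambda W)^{1-1/k}$. Together with (\ref{m1}) this gives
\[
W\le C\big(1+M_k(t_0)\big)+C\Big(\frac1\lambda+\lambda\int_{t_0}^TD\,dt\Big)W+C(\lambda W)^{1-1/k}.
\]
Choose $\lambda$ large and then $t_0$ close to $T$, so that the middle term is at most $W/2$. Then $W$ is bounded independently of $t_1$.
\end{proof}

Small relative velocities require a weight that is singular at $z=0$. Fix a smooth $\zeta$ with $0\le\zeta\le1$, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge2$. Set
\[
\psi_0=\zeta(z)\frac{z_1}{|z|},\qquad\text{so that}\qquad |\psi_0|\le1,\quad 0\le z_1\psi_0\le2,\quad|\nabla\psi_0|\le\frac C{|z|}.
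\]
Hardy's inequality fails on a two-dimensional sphere, but only by a logarithm, and entropy controls this loss. For $F\ge0$ on $\R^3$ define
\[
\pot F(v)=\int\frac{F(\xi)}{|v-\xi|}\,d\xi,\qquad
\Lambda(F)=\sup_\Sigma\int F(\xi)\log\Big(e+\frac{\br\xi}{\operatorname{dist}(\xi,\Sigma)}\Big)d\xi ,
\]
where the supremum is over all spheres in $\R^3$.

\begin{lemma}\label{hardy}
There is an absolute constant $C$ such that for every sphere $\Sigma$ with center $w$,
\begin{equation}\label{hardy1}
\int_\Sigma(\pot F)^2g^2\le C\Lambda(F)^2\int_\Sigma\big(|\nS g|^2+\theta g^2\big).
\end{equation}
Moreover, for $h(x,v)\ge0$, any interval $E\subset\T$ and any $K\ge1$,
\begin{equation}\label{hardy2}
\Lambda\Big(\int_Eh\,dx\Big)\le C\int_{E\times\R^3}h\Big(\log_+\frac hK+\log(e\br v)\Big)+CK|E| .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi\notin\Sigma$. Let $\xi'$ be a nearest point of $\Sigma$, let $d=|\xi-\xi'|$, and let $\ell$ be the minimum of $\br\xi$ and the radius of $\Sigma$. If $|v-\xi|\ge\ell/2$, then $|z|\le2|v-\xi|$ or $\br v\le3|v-\xi|$, so $|v-\xi|^{-2}\le9\theta$.

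If $\Sigma$ contains any other points, then $d<\ell/2$ and they lie in the cap $\Gamma=\{v\in\Sigma:|v-\xi'|<\ell\}$. This cap is a graph with uniformly bounded slope over a disc in the tangent plane at $\xi'$, of radius between $\ell/2$ and $\ell$. Let $y$ be the coordinate in that disc. On $\Gamma$ we have $\br v\le3\br\xi$, hence $\ell^{-2}\le9\theta$, and also $|v-\xi|\ge(|y|+d)/3$. Leray's classical logarithmic Hardy inequality on a disc gives
\[
\int_\Gamma\frac{g^2}{|y|^2\log^2(e\ell/|y|)}\le C\int_\Gamma\big(|\nS g|^2+\ell^{-2}g^2\big).
\]
The function $s\log(e\ell/s)$ increases on $(0,\ell]$, and so is at most $(s+d)\log(e\ell/d)$ there. Altogether,
\[
\Big\|\frac g{|v-\xi|}\Big\|_{L^2(\Sigma)}\le C\log\Big(e+\frac{\br\xi}d\Big)\Big(\int_\Sigma\big(|\nS g|^2+\theta g^2\big)\Big)^{1/2}.
\]
Minkowski's inequality now gives (\ref{hardy1}).

For (\ref{hardy2}) use $hs\le h\log(h/m)+me^s$ with $s=\frac12\log(e+\br\xi/d)$ and $m=K\br\xi^{-4}$. In any unit ball the set $\{d<\sigma\}$ has measure at most $C\sigma$, uniformly in $\Sigma$. Therefore $\int me^s\,d\xi\le CK$, and (\ref{hardy2}) follows.
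\end{proof}

For a function $g(x,v)$ put
\[
A[g]=\int|z|^3|\nS g|^2f_*=\int\bar a\nabla g\cdot\nabla g,\qquad B[g]=\int|z|^3\theta g^2f_* .
\]
Multiply (\ref{hardy1}) by $|z|^3f_*$ and integrate over the radius, $w$ and $x$. For $F=F(x,\xi)$ we obtain
\begin{equation}\label{hardy3}
\int|z|^3(\pot F)^2g^2f_*\le C\sup_x\Lambda(F(x,\cdot))^2\,\big(A[g]+B[g]\big).
\end{equation}
By (\ref{D}), $A[\sqrt f]=D/4+2N$, and clearly $B[\sqrt f]\le N+P_2$. So for $F=F(\xi)$, (\ref{weak2}) gives
\begin{equation}\label{weak3}
\Big|\int Q\varphi\Big|\le C\Lambda(F)\,D^{1/2}(D+N+P_2)^{1/2}\qquad\text{if }|\nabla\varphi|\le\pot F .
\end{equation}

The next lemma supplies the smallness that replaces the small charge assumption of \cite{Zhang}.

\begin{lemma}\label{small}
We have $\int_0^TN\,dt<\infty$. Moreover,
\[
\varepsilon(r):=\sup_{t<T,\ |E|\le2r}\Big\{\Lambda\Big(\int_Ef\,dx\Big)+\int_{E\times\R^3}\br v^4f\Big\}\longrightarrow0\qquad\text{as }r\to0,
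\]
where $E$ ranges over intervals.
\end{lemma}

\begin{proof}
Apply Lemma \ref{uncertainty} to $\sqrt f$ with $\vartheta=|z|^{-2}$ and $\delta=1/4$, and integrate against $|z|^3f_*$. Since $z_1^2/|z|\le z_1\psi_0+|z|^3$,
\[
N\le\frac D{16}+\frac N2+C\int z_1\psi_0ff_*+CP_2 .
\]
Use (\ref{bony}) with $h=\tilde h=f$, $\psi=\psi_0$ and $r=1/2$. Both $J$ and the nonlocal term are bounded. The gradients of $\varphi$ and $\tilde\varphi$ are at most $C\pot F$ with $F=\int f\,dx$, and $\Lambda(F)\le C$ by (\ref{hardy2}) and (\ref{basic}). Thus (\ref{weak3}), (\ref{basic}) and Lemma \ref{moments} give
\[
\int_0^tN\,d\tau\le C+C\Big(\int_0^tN\,d\tau\Big)^{1/2},\qquad t<T .
\]
This proves the first assertion.

Next take the convex function $\Phi_K(s)=(s+K)\log(1+s/K)-s$ in (\ref{renorm}). Then
\[
\sup_{t<T}\int\Phi_K(f)\le\int\Phi_K(f(0))+\int_0^T\!\!\int\bar c\,\big(f-K\log(1+f/K)\big)\,dt .
\]
The last integrand lies between $0$ and $\bar cf$, and $\int\bar cf=8N$ is integrable in time. By dominated convergence the right side tends to $0$ as $K\to\infty$. Since $s\log_+(s/K)\le C\Phi_K(s)$,
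\begin{equation}\label{equi}
\lim_{K\to\infty}\ \sup_{t<T}\int f\log_+(f/K)=0 .
\end{equation}
The bounds on $M_5$ and $\int f\log_+f$ imply that $\int_{E\times\R^3}\br v^4f\to0$ as $|E|\to0$, uniformly in $t$. For the other part of $\varepsilon(r)$ use (\ref{hardy2}) and (\ref{equi}), letting first $r\to0$ and then $K\to\infty$.
\end{proof}

\section{$L^\infty$ bound of the classical solution}

Let $u=\br v^8f$. For $p\ge2$ set
\[
h=u^p,\qquad g=u^{p/2},\qquad X_p=\int h,\qquad A=A[g],\qquad B=B[g],
\]
and let $Y(t)=e+\sup_{[0,t]\times\T\times\R^3}u$. From $Q=\bar a:D^2f+\bar cf$ we compute
\begin{equation}\label{heq}
(\partial_t+v_1\partial_x)h=S:=\nabla\cdot(\bar a\nabla h-\bar\beta h)-\frac{4(p-1)}p\,\bar a\nabla g\cdot\nabla g+(p\bar V+\operatorname{div}\bar\beta)h ,
\end{equation}
where $\beta=b(z)+16\br v^{-2}a(z)v$ and
\begin{align*}
V&=8|z|-\frac{16|z|^3}{\br v^2}+\frac{80|z||v\times z|^2}{\br v^4},\\
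\operatorname{div}_v\beta&=-8|z|+\frac{32|z|(|z|^2-z\cdot v)}{\br v^2}-\frac{32|z||v\times z|^2}{\br v^4}.
\end{align*}
We always have $|\beta|\le C|z|^3\theta^{1/2}$ and $|V|+|\operatorname{div}_v\beta|\le C|z|^3\theta$. As $\br w/\br v\to0$, both $V/(|z|^3\theta)$ and $\operatorname{div}_v\beta/(|z|^3\theta)$ tend to $-4$. (This good sign of a polynomial weight is also used in \cite{GHS}.) Hence, for an absolute constant $C_0$,
\begin{equation}\label{energy}
X_p'+2A+pB\le Cp\int_{\br v\le C_0\br w}|z|^3\theta\,hf_* .
\end{equation}
Testing (\ref{heq}) with $\varphi(x,v)$ and using the Cauchy--Schwarz inequality, we also get
\begin{equation}\label{source}
\Big|\int S\varphi\Big|\le Cp\|\varphi\|_\infty(A+B)+C(A+B)^{1/2}\Big(\int|z|^3|\nabla\varphi|^2hf_*\Big)^{1/2}.
\end{equation}
The constants in (\ref{energy}) and (\ref{source}) do not depend on $p$.

We first show that a single $L^p$ norm controls the supremum. No lower bound on the mass density is needed, because ellipticity is used only where the production term is large.

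\begin{lemma}\label{moser}
For $t_1<T$, $\ Y(t_1)\le C\big(1+\sup_{[0,t_1]}X_{72}\big)$.
\end{lemma}

\begin{proof}
Constants in this proof are independent of $p$ and $t_1$. Write $Y=Y(t_1)$, and put
\[
\mu(t,x)=\int\br w^4f_*\,dw\le CY,\qquad\Omega=\{(t,x)\in[0,t_1]\times\T:\mu\ge1\}.
\]
We claim that
\begin{equation}\label{elliptic}
\bar a\ge cY^{-12}\,\mathrm{Id}\qquad\text{on }\Omega\times\R^3 .
\end{equation}
Indeed, $f_*\le Y\br w^{-8}$, so a ball $|w|\le CY$ contributes at least $1/2$ to $\mu$. Hence $\int f_*\,dw\ge cY^{-4}$. Let $|\xi|=1$. The tube of radius $s$ about the line $v+\R\xi$ has mass at most $CYs^2$. If $s$ is a small multiple of $Y^{-5/2}$, half of the mass lies outside the tube, where $a(z)\xi\cdot\xi=|z||z\times\xi|^2\ge s^3$. This proves (\ref{elliptic}).

For $\br v\le C_0\br w$ we have $|z|^3\theta\le C\br w^4\br v^{-3}$. So the right side of (\ref{energy}) is at most $C_1p\int\mu\br v^{-3}h$. For the rest of this proof replace $u$ by $e^{-C_1t}u$ in the definitions of $h,g,X_p,A,B$. This adds $-C_1ph$ to $S$. Set
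\[
Z_p=\int_{\Omega\times\R^3}\br v^{-3}h\,dv\,dx\,dt,\qquad U_p=X_p(0)+pYZ_p .
\]
Then (\ref{energy}) gives
\begin{equation}\label{Up}
\sup_{[0,t_1]}X_p+\int_0^{t_1}(A+B)\,dt\le CU_p .
\end{equation}

Let $H=\br v^{-2}h$ and define functions of $(t,x)$ by
\[
n=\int H\,dv,\qquad I=\int z_1^2H(v)H(w)\,dv\,dw,\qquad\mathcal F=\int|\nabla\sqrt H|^2dv .
\]
Apply (\ref{bony}) with $\tilde h=h$, $r=1/2$ and $\psi=z_1\br v^{-2}\br w^{-2}$. The functions $\psi$ and $z_1\psi$ are bounded, and $|\varphi|+\br v|\nabla\varphi|\le CX_p$; the same holds for $\tilde\varphi$. By (\ref{source}) the source terms are at most $CpX_p(A+B+X_p)$. With (\ref{Up}) this gives the first of the bounds
\begin{equation}\label{IF}
\int_\Omega I\,dx\,dt\le CpU_p^2,\qquad\int_\Omega\mathcal F\,dx\,dt\le CY^{12}U_p .
\end{equation}
The second follows from (\ref{elliptic}) and (\ref{Up}).

Let $m=n^{-1}\int v_1H\,dv$. Then $I=2n\int(v_1-m)^2H\,dv$ and $n=-\int(v_1-m)\partial_{v_1}H\,dv$. The Cauchy--Schwarz inequality gives $n^3\le2I\mathcal F$. Sobolev's inequality gives $\|H\|_{L^3_v}\le C\mathcal F$. Hence, with $\kappa=9/7$,
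\[
\int H^\kappa dv\le n^{6/7}\|H\|_{L^3_v}^{3/7}\le CI^{2/7}\mathcal F^{5/7}.
\]
Since $H^\kappa\ge\br v^{-3}h^\kappa$, H\"older's inequality and (\ref{IF}) yield $Z_{\kappa p}\le(CpY^7U_p)^\kappa$.

Choose $C_2\ge1$ with $X_p(0)\le C_2^p$ for all $p\ge2$, and let $W_p=(C_2^p+Z_p)^{1/p}$. Then
\[
W_{\kappa p}\le(Cp^2Y^8)^{1/p}W_p .
\]
For $p_j=72\kappa^j$, $j\ge0$, we have $\sum_j8/p_j=1/2$, so $W_{p_j}\le CY^{1/2}W_{72}$. By (\ref{Up}), $\sup X_p^{1/p}\le(CpY)^{1/p}W_p$. Letting $p=p_j\to\infty$, we find $Y\le CY^{1/2}W_{72}$. Thus $Y\le CW_{72}^2\le C(1+Z_{72})$, which proves the lemma.
\end{proof}

Now fix $p=72$ and write $X=X_{72}$. Let $J$ be the Bony functional with
\[
h=u^{72},\qquad\tilde h=f,\qquad\psi=\psi_0+\psi_1,\qquad\psi_1=z_1\br w^3\br v^{-2}.
\]
Our Glimm functional is $X-KJ$.

\begin{lemma}\label{glimm}
There exist $K>0$ and $r\in(0,1/2]$ such that $K|J|\le X/2$ on $[0,T)$, and
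\[
\frac d{dt}(X-KJ)\le C(1+D+N+P_4)(1+X)\log Y .
\]
\end{lemma}

\begin{proof}
Let $\omega=\br w/R$. Then $\omega\le1$, $|\nabla_v\omega|\le\theta^{1/2}$, and $\omega\ge c$ where $\br v\le C_0\br w$. Also
\[
|z|^3\theta^2\omega^2\le\frac{2\omega^2}{|z|}+\frac{2|z|^3\omega^2}{\br v^4}\le C\Big(\frac{\zeta(z)}{|z|}+\frac{\br w^3}{\br v^2}\Big).
\]
Lemma \ref{uncertainty}, applied to $\omega g$ with $\vartheta=\theta$, therefore gives
\[
\int|z|^3\theta\omega^2hf_*\le2\delta(A+B)+\frac C\delta\int z_1\psi\,hf_* .
\]
Insert this in (\ref{energy}) with $\delta$ small. For an absolute constant $K$,
\begin{equation}\label{g1}
X'+A+B\le K\int z_1\psi\,hf_* .
\end{equation}

We estimate the right side by (\ref{bony}). Since $z_1\psi\le C\br w^5$, the nonlocal term is at most $CX/r$ by Lemma \ref{moments}. With $F(x,\cdot)=\int_{|x-y|<r}f(y,\cdot)\,dy$ we have
\[
|\varphi|\le C\varepsilon(r),\qquad|\nabla\varphi|\le C\pot F+C\varepsilon(r)\br v^{-1}.
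\]
By (\ref{source}) and (\ref{hardy3}),
\[
|J|\le C\varepsilon(r)X,\qquad\Big|\int S\varphi\Big|\le C\varepsilon(r)(A+B),
\]
with $C$ independent of $r$. Using Lemma \ref{small}, fix $r$ so that $CK\varepsilon(r)\le1/2$. Then $K|J|\le X/2$, and (\ref{g1}) becomes
\begin{equation}\label{g2}
\frac d{dt}(X-KJ)\le CX+K\Big|\int Q\tilde\varphi\Big| .
\end{equation}

Split $\tilde\varphi=\tilde\varphi_0+\tilde\varphi_1$ according to $\psi=\psi_0+\psi_1$. We have $|D^2\tilde\varphi_1|\le CX\br w^2$ and $|\nabla\tilde\varphi_0|\le C\pot(\int h\,dx)$. By (\ref{weak1}) and (\ref{weak3}),
\begin{equation}\label{g3}
\Big|\int Q\tilde\varphi\Big|\le CXP_4+C\Lambda\Big(\int h\,dx\Big)(D+N+P_2).
\end{equation}
To bound $\Lambda$, note that $\log_+h\le72\log Y$. Where $\br v\le Y^{72}$ we have $\log\br v\le72\log Y$. Elsewhere
\[
h\log\br v\le Y^{71}\br v^9f\le\br v^{10}f .
\]
So (\ref{hardy2}) and the bound on $M_{10}$ give $\Lambda(\int h\,dx)\le C(1+X)\log Y$. The lemma follows from (\ref{g2}), (\ref{g3}) and $P_2\le P_4$.
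\end{proof}

Combining the last two lemmas gives the a priori estimate.

\begin{proposition}\label{apriori}
Let $f$ be a classical solution of (\ref{landau}) on $[0,T)$, $T<\infty$, which is smooth and positive up to $t=0$. Then $\br v^8f$ is bounded on $[0,T)\times\T\times\R^3$.
\end{proposition}

\begin{proof}
Let $X^*(t)=e+\sup_{[0,t]}X$. By Lemma \ref{moser}, $\log Y\le C\log X^*$. By Lemma \ref{glimm},
\[
X^*(t)\le C+C\int_0^t(1+D+N+P_4)\,X^*\log X^*\,d\tau .
\]
The factor $1+D+N+P_4$ is integrable on $(0,T)$, by (\ref{basic}) and Lemmas \ref{moments} and \ref{small}. Osgood's lemma shows that $X^*$ is bounded. By Lemma \ref{moser}, so is $Y$.
\end{proof}

\section{Proof of the main result}

The local theory is stated for the equation $f_t+v\cdot\nabla_xf=Q$ with $x\in\T^3$. In this section we use Definition \ref{def}, (A1) and (A2) in that setting. We need the following results of Snelson and Taylor \cite[Theorems 1.1 and 1.2, Section 6, Proposition 2.5]{ST}, for $\gamma=1$.
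\begin{description}
\item[(L1)] If $f_0$ satisfies (A1) and (A2), there is a classical solution on some $[0,T_1)$. The time $T_1>0$ depends only on $\rho$ and on an upper bound for $\|e^{\rho\br v}f_0\|_\infty$. Any classical solution on $[0,T_1)$ with the same datum agrees with it for small $t$.
\item[(L2)] Suppose that on a compact time interval a solution $f$ has $e^{\sigma\br v}f$ bounded and H\"older continuous for some $\sigma>0$, and satisfies the lower bound in (\ref{aniso}) below. Then $e^{\sigma'\br v}D^2f$ is bounded on the second half of the interval, for some $\sigma'>0$.
\end{description}
The positivity hypothesis in \cite{ST} is that, for some $\delta,r>0$, each $x_0$ admits a $v_0$ in a fixed ball with $f_0\ge\delta$ on $B_r(x_0)\times B_r(v_0)$. For continuous data it follows from (A2) by compactness.

Two standard lemmas allow us to restart the solution. Write $\mathcal L=\partial_t+v\cdot\nabla_x-\bar a:D^2$, so that $\mathcal Lf=\bar cf\ge0$.

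\begin{lemma}\label{tail}
Let $f$ be a classical solution on $[0,T)$ whose datum satisfies (A1), and suppose that $\int\br v^4f\,dv\le\mu_0$ everywhere. Then
\[
\|e^{\rho\br v}f(t)\|_\infty\le e^{C_\rho\mu_0t}\|e^{\rho\br v}f_0\|_\infty .
\]
\end{lemma}

\begin{proof}
For $\phi=e^{-\rho\br v}$,
\[
\frac{a(z):D^2\phi}\phi+8|z|\le(\rho^2+\rho)|z||w|^2-\frac{2\rho|z|^3}{\br v}+8|z|\le C_\rho\br w^4 .
\]
For the last step use Young's inequality if $|z|\ge\br v/2$, and $|z|\le\br w$ otherwise. For $\phi=\br v^{-8}$ the left side is the kernel $V$ of Section 3, and $V\le C\br w^3$. So both functions satisfy
\begin{equation}\label{barrier}
\bar a:D^2\phi+\bar c\phi\le C_\rho\mu_0\phi .
\end{equation}
Let $K>\|e^{\rho\br v}f_0\|_\infty$, $\lambda>C_\rho\mu_0$ and $\epsilon>0$, and compare $f$ with $Ke^{\lambda t}(e^{-\rho\br v}+\epsilon\br v^{-8})$. By the decay of $f$, a first contact would occur at a finite velocity and a positive time. This is excluded by (\ref{barrier}). Now let $\epsilon\to0$ and take the infimum over $K$ and $\lambda$.
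\end{proof}

\begin{lemma}\label{restart}
Let $f$ be a classical solution on $[0,T)$ whose datum satisfies (A1) and (A2), and let $0<t_0<T$. Then $f(t_0)$ is positive and satisfies (A1) with $\rho/2$ in place of $\rho$. Every classical solution starting from $f(t_0)$ at time $t_0$ equals $f$ as long as both exist.
\end{lemma}

\begin{proof}
\emph{Positivity.} Suppose that $f(t_1,x_1,v_0)>0$ with $t_1>0$, and let $\ell>1$. Choose $r\in(0,1)$ so that $f\ge\delta>0$ when $|v-v_0|\le r$ and $|(t,x)-(t_1,x_1)|\le r$. Put
\[
q=|v-v_0|^2+\ell^2r^{-2}|(t,x)-(t_1,x_1)|^2 .
\]
On the compact set $\{q\le\ell^2,\ |v-v_0|\ge r\}$ the matrix $\bar a$ is positive definite. So the Hopf barrier $\phi=\delta(e^{-\lambda q}-e^{-\lambda\ell^2})$ satisfies $\mathcal L\phi<0$ there for large $\lambda$. Then $f-\phi$ has no interior minimum, and it is nonnegative on the boundary. As $\ell$ is arbitrary, $f(t_1,x_1,\cdot)>0$.

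It remains to exclude a first time $\tau<T$ at which $f(\tau,x,\cdot)\equiv0$ for some $x$. By (A2), $\tau>0$. For $0<s<\tau$ we have $f(s)\ge\delta_s>0$ on $\{|v|\le1\}$. Take $C'$ larger than the supremum of $2\operatorname{tr}\bar a$ over $t\le\tau$, $|v|\le1$. The maximum principle gives
\[
f\ge\delta_s\big(1-|v|^2-C'(t-s)\big)\qquad\text{for }s\le t\le\tau,\ |v|\le1 .
\]
For $\tau-s<1/C'$ this contradicts the choice of $\tau$.

\emph{Regularity.} On a compact subinterval of $(0,T)$, positivity and decay give
\begin{equation}\label{aniso}
c\br v\big(|\xi|^2+|v\times\xi|^2\big)\le\bar a\xi\cdot\xi\le C\br v\big(|\xi|^2+|v\times\xi|^2\big),
\end{equation}
together with $|\bar b|\le C\br v^2$ and $\bar c\le C\br v$. We change variables as in \cite{CSS,Sn}. Given $(t_1,x_1,v_0)$, let $P$ be the identity on $v_0^\perp$ and multiplication by $\br{v_0}^{-1}$ on $\R v_0$. Let $\tau$ be a small fixed multiple of $\br{v_0}^{-3}$, and set
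\[
\hat f(s,y,\xi)=f(t_1+\tau s,\ x_1+\tau sv_0+\tau Py,\ v_0+P\xi).
\]
On the unit cylinder,
\[
\hat f_s+\xi\cdot\nabla_y\hat f=\nabla_\xi\cdot(\tau P^{-1}\bar aP^{-1}\nabla_\xi\hat f)-\tau P^{-1}\bar b\cdot\nabla_\xi\hat f+\tau\bar c\hat f .
\]
By (\ref{aniso}) the diffusion matrix is uniformly elliptic and all coefficients are bounded, independently of $v_0$. For such equations, the H\"older estimate of \cite{GIMV} bounds a $C^\alpha$ norm on a smaller cylinder by $C\|\hat f\|_\infty$, with $\alpha$ and $C$ depending only on these bounds. By Lemma \ref{tail}, $\|\hat f\|_\infty\le Ce^{-\rho\br{v_0}}$. Returning to the original variables costs only a power of $\br{v_0}$. Hence $e^{\rho\br v/2}f$ is bounded and uniformly H\"older continuous on compact subintervals of $(0,T)$. By (L2), $D^2f$ decays exponentially on them.

\emph{Uniqueness.} Let $\tilde f$ be a second solution starting from $f(t_0)$. Put $d=f-\tilde f$ and $e(t)=\|\br v^8d(t)\|_\infty$. Indicating the density in the coefficients, on a compact time interval we have
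\[
\big|\big(\partial_t+v\cdot\nabla_x-\bar a[\tilde f]:D^2-\bar c[\tilde f]\big)d\big|
=\big|\bar a[d]:D^2f+\bar c[d]f\big|\le Ce(t)\br v^{-8}.
\]
Comparison with time-dependent multiples of $\br v^{-8}$, using (\ref{barrier}) for $\tilde f$, gives $e(t)\le C\int_{t_0}^te\,d\tau$. So $d=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Regard $f_0$ as a function on $\T^3\times\R^3$ independent of $x_2,x_3$, and take the solution given by (L1). By Lemma \ref{restart} it has a unique maximal classical extension $f$, defined on some $[0,T_*)$ and positive for $t>0$. Its translates in $x_2$ and $x_3$ have the same datum. They agree with $f$ for small $t$ by (L1), and then for all $t<T_*$ by Lemma \ref{restart}. Thus $f$ solves (\ref{landau})--(\ref{data}).

Suppose that $T_*<\infty$. Proposition \ref{apriori}, applied on $[T_*/2,T_*)$, shows that $\br v^8f$ is bounded on $[0,T_*)$. Then $\int\br v^4f\,dv$ is bounded, and by Lemma \ref{tail} so is $e^{\rho\br v}f$. By Lemma \ref{restart} and (L1), each $f(t_0)$ with $0<t_0<T_*$ generates a classical solution whose lifespan is bounded below independently of $t_0$, and which agrees with $f$ where both exist. For $t_0$ close to $T_*$ this extends $f$ beyond $T_*$, a contradiction. Hence $T_*=\infty$.

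The weighted bound follows from Lemma \ref{tail}, and the conservation laws from Section 2 and continuity at $t=0$. Any other global classical solution agrees with $f$ for small $t$ by (L1), and afterwards by Lemma \ref{restart}.
\end{proof}

\end{document}
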